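\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fn{{\mathfrak n}}
\def\fp{{\mathfrak p}}
\def\bZ{{\mathbb Z}}
\def\bG{{\mathbb G}}
\def\cE{{\mathcal E}}
\def\cO{{\mathcal O}}
\def\cX{{\mathcal X}}
\def\one{{\mathbf 1}}
\def\T{{\mathbf T}}
\def\CatC{{\mathbf C}}
\def\D{{\mathbf D}}
\def\Db{{\mathbf D}^{\mathrm b}}
\def\stmod{\operatorname{\mathbf{stmod}}}
\def\mf{\operatorname{\mathbf{mf}}}
\def\grmf{\operatorname{\mathbf{grmf}}}
\def\thick{\operatorname{Thick}}
\def\level{\operatorname{level}}
\def\ord{\operatorname{ord}}
\def\Supp{\operatorname{Supp}}
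\def\Spec{\operatorname{Spec}}
\def\End{\operatorname{End}}
\def\HHH{\operatorname{H}}
\def\id{\operatorname{id}}
\def\col{\colon}

\title[A uniform thick subcategory theorem]{A uniform thick subcategory theorem for finite groups and complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over a finite group, a finite group scheme, or a complete intersection ring, an object $L$ can be built from an object $M$ once the support of $L$ lies in that of $M$. We prove that the number of steps has a bound that is independent of $M$. For finite groups and complete intersections we also determine that number, up to a constant factor, in terms of discrete valuations. It follows that the Orlov spectrum is finite for the derived and singularity categories of every local complete intersection, for every smooth affine variety, and for the stable category of every finite $p$-group and every unipotent finite group scheme.
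\end{abstract}

\maketitle

\section{Introduction}

Hopkins \cite{Ho} proved that a perfect complex $L$ over a commutative noetherian ring can be built from another one, $M$, using shifts, cones and summands, as soon as the support of $L$ is contained in that of $M$. Analogues were found for finite groups by Benson, Carlson and Rickard \cite{BCR}, for finite group schemes by Friedlander and Pevtsova \cite{FP} (see also \cite{BIKP}), and for complete intersections by Stevenson \cite{St}. Carlson and Iyengar \cite{CI} showed that the cases of finite groups and of artinian complete intersections follow from Hopkins' argument by finite constructions alone.

These theorems do not say how long the construction takes. The least number of steps is the \emph{level} of $L$ with respect to $M$, written $\level_M(L)$. The known proofs go through infinite colimits or through a noetherian induction that depends on $M$. They leave open the possibility that the level tends to infinity as $M$ varies, even when $L$ is the trivial module of an elementary abelian group.

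The purpose of this paper is to rule this out, and to compute the level up to a constant. Let $G$ be a finite group scheme over a field $k$, and let $T$ be the direct sum of the simple $kG$-modules. We prove that \emph{for each finite dimensional $kG$-module $L$ there is an integer $N$ such that}
\[
V_G(L)\subseteq V_G(M)\quad\Longrightarrow\quad \level_{M\otimes T}(L)\le N
\]
\emph{in the stable category, for every finite dimensional module $M$} (Theorem~\ref{thm:schemes}). Here $V_G(-)$ is the support variety. For finite groups this holds for complexes as well (Theorem~\ref{thm:groups}). The corresponding statement, without the factor $T$, holds in the bounded derived category of every local complete intersection ring (Corollary~\ref{cor:local}).

The computation of levels takes the following form. Let $R$ be the quotient of an excellent regular ring $Q$ by a regular sequence of length $c$, and set $d=\dim Q+c$. To complexes $L,M$ over $R$ we attach a number $\lambda(L,M)$. It is the rounded-up supremum of the ratios of their orders of vanishing along arcs, and so is a kind of \L ojasiewicz exponent. Theorem~\ref{thm:ci} states that
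\[
\lambda(L,M)\ \le\ \level_M(L)\ \le\ (d+1)^2\,\lambda(L,M).
\]
There is a similar estimate for every finite group. Thus supports decide whether the level is finite, and arcs decide how large it is.

One application concerns the \emph{Orlov spectrum} of a triangulated category, the set of generation times of its strong generators. Its least element is the dimension studied by Rouquier \cite{Ro}. Orlov \cite{Or} introduced this set and raised the question of its boundedness. Ballard, Favero and Katzarkov \cite{BFK} proved that it is finite for singularity categories of isolated hypersurface singularities, and Takahashi \cite{Ta} extended this to a class of isolated singularities that he calls uniformly dominant. In those cases the singularity category has no proper nonzero thick subcategory, and the residue field can be extracted from any nonzero object. We obtain finiteness for all local complete intersections, of any codimension and with any singular locus, for all smooth affine varieties, and for all finite $p$-groups and unipotent finite group schemes. To our knowledge this was open for the polynomial ring in two variables and for elementary abelian groups of arbitrary rank.

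Our starting point is the relation between levels and tensor nilpotence, which underlies \cite{Ho,CI} and has been developed in \cite{AIN,CPW,Ma}. We test nilpotence on discrete valuation rings in place of residue fields. The passage from valuations back to a regular ring, by way of a blow-up, is modelled on proofs of the Brian\c con--Skoda theorem, in particular those of Lipman and Teissier \cite{LT} and of Ma, McDonald, R.G. and Schwede \cite{MMRS}. The use of Gabber's uniformization theorem for descent follows Aoki \cite{Ao}, and also \cite{MMRS}. Discrete valuation rings have been used by Zhu \cite{Zh} to study tensor ideals in half-bounded derived categories. The reduction from finite groups to complete intersections is that of \cite{CI}. As Carlson and Iyengar point out, that reduction is not available for group schemes. We replace it by applying Suslin's detection theorem \cite{Su} to one algebra that accounts for all modules $M$ at once.

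Two limitations should be noted. For groups our results concern tensor ideals; for the lattice of all thick subcategories see \cite{GS}. For group schemes we treat modules and not arbitrary complexes, and we prove the uniform bound but not the two-sided estimate.

\medskip

Section~\ref{sec:levels} collects formal properties of levels. Section~\ref{sec:mf} introduces matrix factorizations, and Section~\ref{sec:arcs} proves the two main theorems for them. These are translated to complete intersections in Section~\ref{sec:ci}. Finite groups are treated in Section~\ref{sec:kg} and finite group schemes in Section~\ref{sec:schemes}.

Throughout, excellent rings are commutative and are assumed to have finite Krull dimension. We write $\Db(R)$ for the bounded derived category of finitely generated $R$-modules, and $\D(R)$ for the derived category of all modules.

\section{Levels and tensor nilpotence}
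\label{sec:levels}

Let $\cX$ be a class of objects in a triangulated category $\T$. We write $\thick^1(\cX)$ for the summands of finite direct sums of shifts of objects in $\cX$. For $n>1$, the class $\thick^n(\cX)$ consists of the summands of objects $Y$ that occur in an exact triangle $Y'\to Y\to Y''\to$ with $Y'\in\thick^{n-1}(\cX)$ and $Y''\in\thick^1(\cX)$. Then $\level_M(L)$ is the least positive integer $n$ with $L\in\thick^n(M)$, and is infinite if $L\notin\thick(M)$. Exact functors do not increase levels, and
\begin{equation}
\label{eq:mult}
\cX\subseteq\thick^a(M)\quad\text{implies}\quad \thick^b(\cX)\subseteq\thick^{ab}(M);
\end{equation}
see \cite[\S2]{ABIM}. An object $M$ is a \emph{strong generator} if $\T=\thick^{n+1}(M)$ for some $n$, and the least such $n$ is its \emph{generation time}.

\begin{defi}
An object $L$ of $\T$ is \emph{uniform} if there is an integer $N$ such that $\level_M(L)\le N$ for every $M$ with $L\in\thick(M)$.
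\end{defi}

\begin{lemma}
\label{lem:uniform}
If every object of $\T$ is uniform, then the Orlov spectrum of $\T$ is finite, and every object of $\T/\thick(P)$ is uniform, for any $P\in\T$.
\end{lemma}

\begin{proof}
If the Orlov spectrum is not empty, fix $L$ with $\T=\thick^n(L)$, and let $N$ be a bound for $L$. By \eqref{eq:mult}, every strong generator $M$ satisfies $\T=\thick^{nN}(M)$. For the second statement, $L$ is in $\thick(M)$ in the quotient if and only if it is in $\thick(M\oplus P)$ in $\T$.
\end{proof}

Suppose next that a tensor triangulated category with unit $\one$ acts on $\T$. Given a morphism $\xi\col\one\to C$, we write $\xi^n\col\one\to C^{\otimes n}$ for its $n$th tensor power. The following facts are standard.

\begin{lemma}
\label{lem:tensor}
Let $F\to\one\xrightarrow{\xi}C\to$ be an exact triangle.
\begin{enumerate}
\item If $\xi^a\otimes X=0$ for all $X\in\cX$, then $\xi^{ab}\otimes L=0$ for all $L\in\thick^b(\cX)$.
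\item If $\xi^n\otimes L=0$, then $L$ is in $\thick^n\{F\otimes C^{\otimes i}\otimes L\mid 0\le i<n\}$.
\item For $1\le i\le n$, let $J_i\xrightarrow{\iota_i}\one\xrightarrow{\eta_i}B_i\to$ be exact triangles, and let $g_i\col\one\to P_i$ be morphisms with $g_i\otimes\eta_i=0$. If $\iota_1\otimes\cdots\otimes\iota_n=0$, then $g_1\otimes\cdots\otimes g_n=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Y'\to Y\to Y''\to$ be exact, with $\xi^r\otimes Y'=0$ and $\xi^s\otimes Y''=0$. Then $\xi^s\otimes Y$ factors through $C^{\otimes s}\otimes Y'$, so $\xi^{r+s}\otimes Y=0$. Now use induction on $b$.

(2) By the octahedral axiom, the fibre of $\xi^n\otimes L$ is an iterated extension of the $n$ objects listed. If this morphism is zero, $L$ is a summand of its fibre.

(3) Each $g_i$ factors through $P_i\otimes\iota_i$.
\end{proof}

We will apply (3) to the triangles supplied by the next result.

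\begin{thm}
\label{thm:gabber}
Let $A$ be an excellent ring. There are a regular $A$-algebra $A'$ of finite type and an integer $m$ such that the fibre $\iota\col J\to A$ of $A\to A'$ satisfies $\iota^{\otimes m}=0$ in $\D(A)$.
\end{thm}

Indeed, by Gabber's theorem \cite[Expos\'e VII]{ILO}, the scheme $\Spec A$ has an $h$-cover by a regular scheme, which can be taken to be affine. Bhatt and Scholze \cite[Proposition 11.25]{BhS} prove that every $h$-cover of noetherian schemes has the stated property. See \cite{Ao} for this combination. For algebras of finite type over a field, de Jong's alterations can replace Gabber's theorem.

\section{Matrix factorizations}
\label{sec:mf}

In this section and the next, $S$ is an excellent regular ring of dimension $d$, and $w$ is an element of $S$. A \emph{factorization} of $w$ is a $\bZ/2$-graded finitely generated projective $S$-module with an odd endomorphism $\delta$ such that $\delta^2=w$. The homotopy category $\mf(S,w)$ of factorizations is triangulated.

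If $S$ has a $\bZ$-grading concentrated in even degrees, and $w$ has degree two, one can also consider $\bZ$-graded modules with $\delta$ of degree one. Their homotopy category is denoted $\grmf(S,w)$. The forgetful functor $\grmf(S,w)\to\mf(S,w)$ is faithful, because the component of degree $-1$ of a null-homotopy of a morphism of degree zero is again a null-homotopy. We write $\CatC(w)$ for either category.

The tensor product over $S$ of factorizations of $w$ and $w'$ is a factorization of $w+w'$, and the dual $M^\vee$ of $M\in\CatC(w)$ is in $\CatC(-w)$. In particular, $\CatC(0)$ is tensor triangulated and acts on $\CatC(w)$. It contains $\End(M)=M\otimes M^\vee$.

\begin{lemma}
\label{lem:regular}
One has $\CatC(0)=\thick^{d+1}(S)$.
\end{lemma}

\begin{proof}
Let $X\in\CatC(0)$. The boundaries and the homology of $X$ have resolutions of length at most $d$ by finitely generated graded projective modules. From them one constructs a Cartan--Eilenberg resolution
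\[
0\to F_d\to\cdots\to F_0\to X\to 0,
\]
in which each $F_i$ is the direct sum of a contractible object and a projective module with zero differential. All terms are projective modules. The resolution therefore breaks into short exact sequences that split as sequences of graded modules, and these give exact triangles.
\end{proof}

A $\bZ/2$-graded complex over a commutative ring $A$ is the same as a DG module over $A[u^{\pm1}]$, with $u$ of degree two. We write $\D_2(A)$ for the derived category of these DG modules. Extension of scalars gives a tensor functor $\D(A)\to\D_2(A)$. By Lemma~\ref{lem:regular}, the objects of $\mf(S,0)$ are homotopically projective. Hence $\mf(S,0)$ is a full subcategory of $\D_2(S)$, and tensor products with its objects need not be derived.

For $M\in\CatC(w)$, complete the evaluation map to an exact triangle
\[
M\otimes M^\vee\longrightarrow S\xrightarrow{\ \xi_M\ }C_M\longrightarrow
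\]
in $\CatC(0)$. The evaluation map becomes a split epimorphism after tensoring with $M$, so $\xi_M\otimes M=0$. The construction of $\xi_M$ commutes with base change.

\begin{lemma}
\label{lem:nil-level}
Let $L,M\in\CatC(w)$. If $\xi_M^n\otimes L$ is zero in $\mf(S,w)$, then $\level_M(L)\le n(d+1)$ in $\CatC(w)$.
\end{lemma}

\begin{proof}
The morphism is zero in $\CatC(w)$, by faithfulness of the forgetful functor. By Lemma~\ref{lem:tensor}(2), $L$ is built in $n$ steps from the objects $M\otimes X_i$, where $X_i=M^\vee\otimes C_M^{\otimes i}\otimes L$. Each $X_i$ lies in $\CatC(0)$, so $M\otimes X_i$ is in $\thick^{d+1}(M)$ by Lemma~\ref{lem:regular}.
\end{proof}

\begin{defi}
The \emph{support} of $M\in\CatC(w)$ is the closed subset $\Supp M$ of $\Spec S$ defined by the ideal of elements $a\in S$ for which $a\cdot\id_M$ is null-homotopic.
\end{defi}

Thus $\fp\notin\Supp M$ exactly when $M_\fp$ is contractible. In particular, $L\in\thick(M)$ implies $\Supp L\subseteq\Supp M$. Moreover,
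\begin{equation}
\label{eq:support}
\Supp M=\{\fp\in\Spec S\mid \HHH(\End(M)\otimes k(\fp))\ne0\}.
\end{equation}
To see this, suppose that the homology vanishes at $\fp$. Then there is an odd endomorphism $h$ of $M_\fp$ with $\delta h+h\delta\equiv\id$ modulo $\fp$. By Nakayama's Lemma, $\delta h+h\delta$ is a null-homotopic automorphism, so $M_\fp$ is contractible. The converse is clear.

We write $K(a_1,\dots,a_s)$ for the Koszul complex on elements $a_i$ of $S$. If each $a_i\cdot\id_L$ is null-homotopic, then $L$ is a summand of $K(a_1,\dots,a_s)\otimes L$ in $\mf(S,w)$.

\section{Arcs and Hopkins' theorem}
\label{sec:arcs}

By an \emph{arc} we mean a ring homomorphism $\gamma\col S\to V$ to a discrete valuation ring. No compatibility with gradings is required. We write $t$ for a uniformizer of $V$, and $\gamma^*$ for base change of $\bZ/2$-graded objects along $\gamma$.

\begin{defi}
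\label{defi:lambda}
The \emph{order} $\ord_\gamma(M)$ of $M\in\CatC(w)$ is the least integer $e\ge0$ such that $t^e$ is null-homotopic on $\gamma^*M$. For $L,M\in\CatC(w)$, let $\lambda(L,M)$ be the least positive integer $n$ such that
\[
\ord_\gamma(L)\le n\cdot\ord_\gamma(M)\quad\text{for every arc $\gamma$.}
\]
Either number is infinite if no such integer exists.
\end{defi}

For example, the order of the Koszul complex on generators of an ideal $\fa$ is the value of $\fa V$. So if $L$ and $M$ are Koszul complexes for $\fa$ and $\fb$, then $\lambda(L,M)\le n$ means that $\fb^n$ is integral over $\fa$.

The main results of this section are the following two theorems. Either of them implies Hopkins' theorem for factorizations.

\begin{thm}
\label{thm:estimate}
For all $L,M\in\CatC(w)$ one has
\[
\lambda(L,M)\le\level_M(L)\le(d+1)^2\lambda(L,M).
\]
\end{thm}

\begin{thm}
\label{thm:uniform}
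For each $L\in\CatC(w)$ there is an integer $N$ such that $\level_M(L)\le N$ for all $M\in\CatC(w)$ with $\Supp L\subseteq\Supp M$. In particular, every object of $\CatC(w)$ is uniform.
\end{thm}

The key to both is a tensor nilpotence theorem whose exponent depends only on the dimension.

\begin{prop}
\label{prop:nil}
Let $g\col S\to P$ be a morphism in $\mf(S,0)$. If $\gamma^*g=0$ for every arc $\gamma$, then $g^{\otimes(d+1)}=0$.
\end{prop}

\begin{proof}
We may assume that $S$ is a domain. View $g$ as an even cycle of $P$, and let $U$ be the cokernel of $\delta\col P^{\mathrm{odd}}\to P^{\mathrm{even}}$. For any $S$-algebra $B$, the cycle $g$ is a boundary in $P\otimes B$ if and only if its image in $U\otimes B$ is zero.

Let $\pi\col Y\to\Spec S$ be the normalized blow-up of the product of the nonzero Fitting ideals of $U$. As $S$ is excellent, $\pi$ is projective and birational. Also $\dim Y\le d$.

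\medskip

\emph{Step }1. For each affine open $\Spec B$ of $Y$, the image of $g$ in $U\otimes B$ is zero.

\medskip

It suffices to check this over each local ring $\cO$ of $Y$. The module $U\otimes\cO$ is presented by a matrix whose ideals of minors are all principal. Over a local domain such a matrix can be diagonalized. Indeed, if it is not zero, then one entry $a$ divides all the others, and row and column operations bring it to the form $a(1\oplus\varphi)$. Its ideal of minors of size $j+1$ is $a^{j+1}$ times the ideal of minors of $\varphi$ of size $j$. So the latter ideals are principal, and one continues with $\varphi$.

Thus $U\otimes\cO$ is a direct sum of modules $\cO/(a_i)$. Since $\cO$ is normal, its associated primes have height at most one. At a prime of height one, the image of $g$ vanishes by hypothesis. It also vanishes over the fraction field $F$, by the hypothesis applied to the arc $S\to F[t]_{(t)}$. Hence it is zero.

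\medskip

\emph{Step }2. The scheme $Y$ is covered by $d+1$ affine open sets $Y_i=\Spec B_i$, for $0\le i\le d$.

\medskip

Every finite subset of $Y$ lies in an affine open set, since $Y$ is projective over $S$. Choose $Y_i$ to contain the generic points of the complement of $Y_0\cup\dots\cup Y_{i-1}$. The dimension of the complement then drops at each stage.

\medskip

\emph{Step }3. Let $\iota_i\col J_i\to S$ be the fibre of $S\to B_i$ in $\D(S)$. Then the morphism $\iota=\iota_0\otimes\cdots\otimes\iota_d$ is zero.

\medskip

Let $j_i\col Y_i\to Y$ be the inclusion, and let $\Gamma_i\to\cO_Y$ be the fibre of $\cO_Y\to j_{i*}\cO_{Y_i}$. The composite of $\mathrm L\pi^*\iota_i$ with $\cO_Y\to j_{i*}\cO_{Y_i}$ is adjoint to $J_i\to S\to B_i$, so it is zero. Hence $\mathrm L\pi^*\iota_i$ factors through $\Gamma_i$. As $\Gamma_i$ vanishes on $Y_i$, the derived tensor product of all the $\Gamma_i$ is zero. Therefore $\mathrm L\pi^*\iota=0$. By adjunction, the composite of $\iota$ with $S\to\mathrm R\Gamma(Y,\cO_Y)$ is zero.

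A theorem of Bhatt \cite{Bh} states that $S\to\mathrm R\Gamma(Y,\cO_Y)$ is a split monomorphism in $\D(S)$ whenever $S$ is regular and $Y$ is proper and surjective over $\Spec S$. So $\iota=0$.

\medskip

By Step 1, the composite $S\to P\to P\otimes B_i$ is zero in $\D_2(S)$ for each $i$. The result now follows from Step 3 and Lemma~\ref{lem:tensor}(3).
\end{proof}

\begin{rem}
Residue fields, as used in \cite{Ho,CI}, cannot give such a bound. Over a discrete valuation ring $V$, take $t$ times the unit map $V\to K(t^n)$. It vanishes over the residue field and over the fraction field, but its $j$th tensor power is nonzero for $j<n$.
\end{rem}

\begin{lemma}
\label{lem:dvr}
Let $\gamma$ be an arc. If $\ord_\gamma(M)=\infty$, then $\gamma^*\xi_M=0$. If $\ord_\gamma(L)\le n\cdot\ord_\gamma(M)$ with $n\geq1$, then $\gamma^*(\xi_M^n\otimes L)=0$.
\end{lemma}

\begin{proof}
Set $\xi=\gamma^*\xi_M$, $X=\gamma^*\End(M)$ and $e=\ord_\gamma(M)$. Then $\xi\otimes X=0$. Since $\HHH(X)$ is a $V$-algebra with unit $\id$, its annihilator is $(t^e)$, where $t^\infty=0$. By the theory of elementary divisors, $X$ is a direct sum of shifts of $V$ and of complexes $K(t^j)$.

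If $e=\infty$, then a shift of $V$ is a summand of $X$, so $\xi=0$. If $e=0$, then $\gamma^*L$ is contractible. In the remaining case a shift of $K(t^e)$ is a summand of $X$, so $\xi\otimes K(t^e)=0$. Now $K(t^{ne})$ is in $\thick^n(K(t^e))$, so $\xi^n\otimes K(t^{ne})=0$ by Lemma~\ref{lem:tensor}(1). Finally, $\gamma^*L$ is a summand of $K(t^{ne})\otimes\gamma^*L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
In a $V$-linear triangulated category, if $t^e$ annihilates an object $X$, then $t^{ne}$ annihilates every object of $\thick^n(X)$. Applied to $X=\gamma^*M$, this gives the first inequality.

For the second, suppose that $n=\lambda(L,M)$ is finite. The morphism $\xi_M^n\otimes L$ corresponds to a morphism
\[
g\col S\longrightarrow C_M^{\otimes n}\otimes\End(L)
\]
in $\mf(S,0)$. By Lemma~\ref{lem:dvr} it vanishes on every arc, so $g^{\otimes(d+1)}=0$ by Proposition~\ref{prop:nil}. Under the multiplication of $\End(L)$, the morphism $g^{\otimes(d+1)}$ is carried to the one corresponding to $\xi_M^{n(d+1)}\otimes L$. The latter is therefore zero, and Lemma~\ref{lem:nil-level} applies.
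\end{proof}

\begin{lemma}
\label{lem:full}
Let $A'$ be an excellent regular $S$-algebra of dimension $d'$. If the image of $\Spec A'$ lies in $\Supp M$, then $\xi_M^{d'+1}\otimes A'=0$ in $\mf(A',0)$.
\end{lemma}

\begin{proof}
Let $\gamma\col S\to A'\to V$ be an arc that factors through $A'$. By \eqref{eq:support}, the complex $\End(M)$ has nonzero homology over the fraction field of $V$. So $\ord_\gamma(M)=\infty$, and $\gamma^*\xi_M=0$ by Lemma~\ref{lem:dvr}. Now apply Proposition~\ref{prop:nil} over $A'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Let $\fa=(a_1,\dots,a_s)$ be the ideal of elements that are null-homotopic on $L$, and set $A=S/\fa$. Choose $A'$ and $m$ as in Theorem~\ref{thm:gabber}, and set $n=m(\dim A'+1)$. These choices depend only on $L$.

Suppose that $\Supp L\subseteq\Supp M$. Lemma~\ref{lem:full} applies to $A'$. Hence, by Lemma~\ref{lem:tensor}(3) in $\D_2(A)$, the base change of $\xi_M^n$ to $A$ is zero. It follows that $\xi_M^n\otimes U=0$ in $\D_2(S)$ for every $A$-module $U$.

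The complex $K=K(a_1,\dots,a_s)$ has at most $s+1$ nonzero homology modules, and they are $A$-modules. By Lemma~\ref{lem:tensor}(1), the morphism $\xi_M^{n(s+1)}\otimes K$ is zero in $\D_2(S)$, and thus in $\mf(S,0)$. As $L$ is a summand of $K\otimes L$, we get $\xi_M^{n(s+1)}\otimes L=0$. By Lemma~\ref{lem:nil-level}, one can take $N=n(s+1)(d+1)$.
\end{proof}

\section{Complete intersection rings}
\label{sec:ci}

Let $Q$ be an excellent regular ring, let $f_1,\dots,f_c$ be a regular sequence in $Q$, and set $R=Q/(f_1,\dots,f_c)$. Put
\[
S=Q[\chi_1,\dots,\chi_c]\quad\text{and}\quad w=f_1\chi_1+\dots+f_c\chi_c,
\]
with $Q$ in degree zero and each $\chi_i$ in degree two. Burke and Stevenson \cite[\S7]{BS} construct a $Q$-linear equivalence of triangulated categories
\begin{equation}
\label{eq:bs}
\Db(R)\simeq\grmf(S,w).
\end{equation}
They give the variables degree one and write a factorization as a pair of graded modules. Placing the two modules in even and odd degrees gives the description used here. For $c=0$ the right side is the category of perfect complexes over $Q$.

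We define $\lambda(L,M)$ for $L,M\in\Db(R)$ by means of \eqref{eq:bs}. Theorems~\ref{thm:estimate} and \ref{thm:uniform} then read as follows.

\begin{thm}
\label{thm:ci}
Set $d=\dim Q+c$. For all $L,M\in\Db(R)$ one has
\[
\lambda(L,M)\le\level_M(L)\le(d+1)^2\lambda(L,M).
\]
Moreover, every object of $\Db(R)$ is uniform. \qed
\end{thm}

For local rings no excellence hypothesis is needed.

\begin{cor}
\label{cor:local}
Let $R$ be as above, or let $R$ be any local complete intersection ring. Every object of $\Db(R)$, and of the singularity category $\Db(R)/\thick(R)$, is uniform. Both categories have finite Orlov spectrum.
\end{cor}

\begin{proof}
The completion $\widehat R$ of a local complete intersection is the quotient of an excellent regular ring by a regular sequence. Letz \cite{Le} proved that $\level_M(L)=\level_{\widehat M}(\widehat L)$ for all $L,M\in\Db(R)$, where $R$ is any noetherian local ring. So in both cases every object of $\Db(R)$ is uniform, by Theorem~\ref{thm:ci}. Now apply Lemma~\ref{lem:uniform}.
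\end{proof}

When $R$ is excellent, these Orlov spectra are not empty \cite{Ao}. In two cases the bound is explicit.

\begin{cor}
\label{cor:explicit}
Let $M\in\Db(R)$ be an object with $\thick(M)=\Db(R)$.
\begin{enumerate}
\item If $R$ is an excellent regular ring of dimension $d$, then the generation time of $M$ is at most $d(d+2)$.
\item If $R$ is an artinian local complete intersection of embedding dimension $r$ and Loewy length $\ell$, then the generation time of $M$ is less than $\ell(r+1)(2r+1)$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Take $Q=R$. Since $\lambda(R,M)$ is finite and $R$ has infinite order along every arc, so does $M$. Hence $\lambda(L,M)=1$ for all $L$, and $\level_M(L)\le(d+1)^2$.

(2) Choose $Q$ to be complete and local, with maximal ideal $\fn=(z_1,\dots,z_r)$ and residue field $k$, and with $f_1,\dots,f_r$ in $\fn^2$. Then $\dim S=2r$. We identify complexes with factorizations.

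Write $w=\sum z_iw_i$, with $w_i\in\fn S$ of degree two. The Koszul factorization associated with this expression has differential equal to zero modulo $\fn S$. By \eqref{eq:support} its support contains $\Spec k[\chi_1,\dots,\chi_r]$, and hence so does $\Supp M$. Lemma~\ref{lem:full} gives
\[
\xi_M^{r+1}\otimes k[\chi_1,\dots,\chi_r]=0.
\]
The complex $K=K(z_1,\dots,z_r)$ resolves $k[\chi_1,\dots,\chi_r]$ over $S$, so $\xi_M^{r+1}\otimes K=0$.

The object $k$ of $\Db(R)$ is annihilated by $\fn$, so it is a summand of its tensor product with $K$. By Lemma~\ref{lem:nil-level}, one has $\level_M(k)\le(r+1)(2r+1)$. Finally, $\Db(R)=\thick^\ell(k)$, as one sees by filtering a complex by the powers of $\fn$.
\end{proof}

\section{Group algebras}
\label{sec:kg}

Let $G$ be a finite group and $k$ a field of characteristic $p>0$. Let $T$ be the direct sum of the simple $kG$-modules. The radical filtration shows that each finite dimensional module is in $\thick^{|G|}(T)$. So the tensor ideal thick subcategory of $\Db(kG)$ generated by $M$ is $\thick(M\otimes T)$. By \cite[\S6]{CI}, it consists of the complexes $L$ with $V_G(L)\subseteq V_G(M)$.

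The group algebra of an elementary abelian $p$-group $E$ of rank $r$ is isomorphic to $k[z_1,\dots,z_r]/(z_1^p,\dots,z_r^p)$. Fix such an isomorphism for each elementary abelian $p$-subgroup $E$ of $G$, and set
\[
\lambda_G(L,M)=\max_E\ \lambda(L{\downarrow}_E,M{\downarrow}_E).
\]

\begin{thm}
\label{thm:groups}
There is a constant $c$, depending only on $G$ and $k$, such that
\[
c^{-1}\lambda_G(L,M)\le\level_{M\otimes T}(L)\le c\,\lambda_G(L,M)
\]
for all $L,M\in\Db(kG)$. For each $L$ there is an integer $N$ such that $\level_{M\otimes T}(L)\le N$ for all $M\in\Db(kG)$ with $V_G(L)\subseteq V_G(M)$.
\end{thm}

\begin{proof}
Let $n$ be the maximum over $E$ of the level of $L{\downarrow}_E$ with respect to $M{\downarrow}_E$. Since $T{\downarrow}_E$ is in $\thick^{|G|}(k)$, restriction gives
\[
n\le|G|\cdot\level_{M\otimes T}(L).
\]

Set $P=\bigoplus_Ek[G/E]$. By a theorem of Carlson \cite{C}, see also \cite[\S6]{CI}, the number $a=\level_P(k)$ is finite. Hence $L$ is in $\thick^a(L\otimes P)$. Induction from the subgroups $E$ and Frobenius reciprocity show that $L\otimes P$ is in $\thick^n(M\otimes P)$. Moreover, $M\otimes P$ is in $\thick^{|G|}(M\otimes T)$. By \eqref{eq:mult},
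\[
\level_{M\otimes T}(L)\le a\,|G|\,n.
\]
Both assertions now follow from Theorem~\ref{thm:ci}, applied to the rings $kE$.
\end{proof}

For a $p$-group one has $T=k$, and Lemma~\ref{lem:uniform} gives the next result.

\begin{cor}
If $G$ is a finite $p$-group, then every object of $\Db(kG)$ and of $\stmod(kG)$ is uniform, and both categories have finite Orlov spectrum. \qed
\end{cor}

For $G=(\bZ/p)^r$, Corollary~\ref{cor:explicit} shows that all generation times in these two categories are less than $(r(p-1)+1)(r+1)(2r+1)$.

\section{Finite group schemes}
\label{sec:schemes}

Let $G$ be a finite group scheme over a field $k$ of characteristic $p>0$. We write $\cO(G)$ for its coordinate ring, $kG$ for its group algebra, and $T$ for the direct sum of the simple $kG$-modules. For finite dimensional modules $L$ and $M$, the inclusion $V_G(L)\subseteq V_G(M)$ implies that $L$ is in the thick subcategory of $\stmod(kG)$ generated by $M\otimes T$; see \cite{FP,BIKP}.

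\begin{thm}
\label{thm:schemes}
For each $L\in\stmod(kG)$ there is an integer $N$ such that $\level_{M\otimes T}(L)\le N$ for all $M\in\stmod(kG)$ with $V_G(L)\subseteq V_G(M)$.
\end{thm}

A group scheme is \emph{elementary} if it has the form $\bG_{a(r)}\times E$, with $r\ge0$ and $E$ an elementary abelian $p$-group. Its group algebra has the form $k[y_1,\dots,y_s]/(y_1^p,\dots,y_s^p)$. We use the following theorem of Suslin \cite{Su}. It is essential for us that the algebra may have infinite dimension.

\begin{thm}
\label{thm:suslin}
Let $\Lambda$ be a unital associative $G$-algebra, and let $z\in\HHH^*(G,\Lambda)$ be homogeneous of even degree. Suppose that for each field extension $K/k$ and each elementary subgroup scheme $\cE$ of $G_K$, the restriction of $z$ to $\HHH^*(\cE,\Lambda\otimes K)$ is nilpotent. Then $z$ is nilpotent. \qed
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:schemes}]
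Fix $L$, which we may assume is not projective. Let $\mathcal M$ be a set of representatives for the nonzero finite dimensional modules $M$ such that $L$ lies in the thick tensor ideal of $\Db(kG)$ generated by $M$. That ideal contains the projective modules. So $\mathcal M$ includes every $M$ in the statement.

For $M\in\mathcal M$, let $U_M$ be the kernel of the evaluation map $M\otimes M^*\to k$, and let $\xi_M\col k\to U_M[1]$ be the connecting morphism. As before, $\xi_M\otimes M=0$. We will find an integer $n$ such that
\begin{equation}
\label{eq:goal}
\xi_M^n\otimes L=0\quad\text{in $\Db(kG)$, for all $M\in\mathcal M$.}
\end{equation}
This suffices. By Lemma~\ref{lem:tensor}(2), $L$ is then built in $n$ steps from modules of the form $M\otimes X$. Each of these is in $\thick^\ell(M\otimes T)$, where $\ell$ is the Loewy length of $kG$.

The vanishing in \eqref{eq:goal} can be tested after extending the field, so we assume that $k$ is algebraically closed. Form the $G$-algebras
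\[
\Lambda_M=\Big(\bigoplus_{i\ge0}U_M^{\otimes i}\Big)\otimes\End_k(L)
\qquad\text{and}\qquad
\Lambda=\prod_{M\in\mathcal M}\Lambda_M,
\]
where the first factor of $\Lambda_M$ is the tensor algebra. The product is a $G$-algebra because $\cO(G)$ is finite dimensional. Let $z_M\in\HHH^1(G,\Lambda_M)$ be the class $\xi_M\otimes\id_L$. Then $z_M^n=0$ if and only if $\xi_M^n\otimes L=0$. The classes $z_M$ define an element $z$ of
\[
\HHH^1(G,\Lambda)=\prod_{M\in\mathcal M}\HHH^1(G,\Lambda_M),
\]
and \eqref{eq:goal} says that $z$ is nilpotent. We verify the hypothesis of Theorem~\ref{thm:suslin} for $z^2$.

\medskip

\emph{Step }1. The elementary subgroup schemes lie in finitely many graded families.

\medskip

Fix an elementary abelian $p$-subgroup $E$ of $G(k)$ and an integer $r\ge0$ with $p^r\le\dim_k\cO(G)$. Set $\cE=\bG_{a(r)}\times E$. The homomorphisms $\bG_{a(r)}\to G$ that commute with $E$ form an affine scheme $\Spec A$ of finite type; compare \cite{SFB}. It is a closed subscheme of the space of linear maps
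\[
\varphi=\sum_j\varphi_jx^j\col\cO(G)\longrightarrow k[x]/(x^{p^r})
\]
for which $\varphi_0$ is the counit. It is stable under rescaling of $x$. So $A$ is graded, with the coordinates of $\varphi_j$ in degree $j$, and its homogeneous components are finite dimensional.

Grade $\cO(\cE)$ by placing $x$ in degree $-1$ and the functions on $E$ in degree zero. The universal homomorphism $\nu\col\cE_A\to G_A$ is then given by a map from $\cO(G)$ to the degree zero part of $A\otimes\cO(\cE)$.

One has $G(K)=G(k)$ for every extension $K/k$. So each elementary subgroup scheme of $G_K$ is obtained from one of these finitely many families by base change along a map $A\to K$. It is thus enough to prove, for each family, that $\nu^*z$ is nilpotent in $\HHH^*(\cE_A,\Lambda\otimes A)$.

\medskip

\emph{Step }2. There is an integer $n$ such that $\nu^*z_M^n=0$ for all $M\in\mathcal M$.

\medskip

Choose $A'$ and $m$ as in Theorem~\ref{thm:gabber}. The ring
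\[
R=A'\otimes k\cE\cong A'[y_1,\dots,y_s]/(y_1^p,\dots,y_s^p)
\]
is the quotient of an excellent regular ring by a regular sequence. For a finite dimensional $kG$-module $X$, write $X'$ for the $R$-module $X\otimes A'$ defined by $\nu$. The assignment $X\mapsto X'$ is exact and preserves tensor products.

Any finitely generated $R$-module has a finite filtration by the powers of $(y_1,\dots,y_s)$, with $\cE$ acting trivially on the layers. As $A'$ is regular, it follows that $\Db(R)=\thick(A')$. Hence $M'\otimes_{A'}X'$ is in $\thick(M')$ for every $X$, and so $L'\in\thick(M')$ for every $M\in\mathcal M$.

By Theorem~\ref{thm:ci}, the object $L'$ is uniform. So there is an integer $b$, independent of $M$, with $L'\in\thick^b(M')$. By Lemma~\ref{lem:tensor}(1), the image of $z_M^b$ in $\HHH^*(\cE_{A'},\Lambda_M\otimes A')$ is zero.

Now apply Lemma~\ref{lem:tensor}(3) in the derived category of $A\otimes k\cE$, with the derived tensor product over $A$. The triangle from Theorem~\ref{thm:gabber} is given the trivial action of $\cE$. We conclude that the $m$th tensor power of $\nu^*z_M^b$ is zero. Thus one can take $n=bm$.

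\medskip

\emph{Step }3. For this $n$, one has $\nu^*z^n=0$.

\medskip

This needs an argument, because $-\otimes A$ does not commute with products. For any $kG$-module $X$, the cohomology $\HHH^*(\cE_A,X\otimes A)$ is computed by the Hochschild complex, whose $i$th term is
\[
X\otimes A\otimes\cO(\cE)^{\otimes i}.
\]
Place $X$ in degree zero. By Step 1, the differential preserves the grading, and cochains restricted from $G$ along $\nu$ have degree zero.

The part of degree zero is a direct summand of this complex. Its $i$th term is $X\otimes W_i$, where $W_i$ is the degree zero part of $A\otimes\cO(\cE)^{\otimes i}$. Each $W_i$ is finite dimensional. So this summand, and hence its cohomology, commutes with products in $X$. The class $\nu^*z^n$ lies in the cohomology of the summand for $X=\Lambda$, and all its components vanish by Step 2. Therefore it is zero.

\medskip

Theorem~\ref{thm:suslin} now shows that $z$ is nilpotent, which proves \eqref{eq:goal}.
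\end{proof}

If $G$ is unipotent, then $T=k$. Moreover, $L\in\thick(M)$ implies $V_G(L)\subseteq V_G(M)$. Lemma~\ref{lem:uniform} therefore gives the following.

\begin{cor}
If $G$ is a unipotent finite group scheme, then every object of $\stmod(kG)$ is uniform, and its Orlov spectrum is finite. \qed
\end{cor}

\end{document}
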